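# Optimal Weak Spectral Expander Decomposition via Random Walk Entropy

Claude

*Autonomous unpublished manuscript*

## Abstract

Expander decompositions reduce questions about arbitrary graphs and Markov chains to questions about well-connected ones. The classical construction removes an $\varepsilon$ fraction of the edges of an $n$-vertex graph and leaves clusters with spectral gap of order $\varepsilon^2/\log^2 n$, whereas the hypercube only rules out gaps above order $1/\log n$. In this paper, we close this gap for weak decompositions, in which all clusters expand simultaneously within the original graph. We prove a bound that does not involve the size of the graph. For every lazy reversible chain and every time $T$, there is a partition with weak spectral gap $\Omega(1/T)$ that cuts an $O(\sqrt{h_T+1/T})$ fraction of the edges, where $h_T$ is the entropy increment of the walk at time $T$. This gives a gap of order $\varepsilon^2/\log n$, which we show is optimal in both parameters. Finally, we give a randomized polynomial-time algorithm that finds the partition.

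## 1 INTRODUCTION

Expander decomposition is a standard tool for working with graphs that mix slowly: one deletes a few edges and treats each remaining cluster as an expander. When expansion is measured by conductance, the best trade-off between deleted edges and cluster quality is known. However, applications to sparsification, linear systems and sampling use the spectral gap rather than the conductance, and the passage from one to the other loses a square. A basic problem is to decide whether this loss is real.

Earlier work falls into four groups: (i) *recursive sparse cuts*, (ii) *flow-based* constructions, (iii) *alternative measures* of cluster quality and (iv) *information-theoretic* clustering. The first approach deletes an $\varepsilon$ fraction of the edges and leaves clusters of conductance $\Omega(\varepsilon/\log n)$, hence spectral gap $\Omega(\varepsilon^2/\log^2 n)$ (Kannan et al., 2004; Trevisan, 2005; Spielman and Teng, 2011). The logarithm in the conductance bound is necessary (Moshkovitz and Shapira, 2015; Alev et al., 2018). The second gives faster algorithms and routing guarantees (Agassy et al., 2023; Bansal et al., 2026; Anand, 2026). It often works with *weak* decompositions, where the clusters need only mix simultaneously in the whole graph (see, e.g., Fleischmann et al., 2025). The third avoids the logarithm by assuming an eigenvalue gap (Oveis Gharan and Trevisan, 2014), or by asking only for low threshold rank (Arora et al., 2010) or small effective resistance (Alev et al., 2018). The fourth chooses clusters that retain information about the future of a random walk (Tishby and Slonim, 2000; Raj and Wiggins, 2008), but does not come with worst-case expansion guarantees. To our knowledge, $\varepsilon^2/\log^2 n$ is the best published spectral bound for general graphs, even for weak decompositions and with unlimited running time.

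### 1.1 Our Contributions

We determine the optimal spectral gap of weak decompositions: it is $\Theta(\varepsilon^2/\log n)$. The guarantee holds for all $\varepsilon$ and all edge weights, and it is matched by examples for $n^{-1/2}\le\varepsilon\le 1/24$ (Theorem 5.3).

This follows from a stronger result in which $\log n$ is replaced by $Th_T$, a quantity that measures the dimension of the chain at time scale $T$ (Theorem 5.2). For example, on graphs of polynomial growth the bound has no dependence on $n$, and at half of all dyadic scales it contains no logarithm. The partition is a local maximum of the deterministic information bottleneck objective (Strouse and Schwab, 2016) for the random walk, with a penalty on cut edges. It can be computed in randomized polynomial time.

Our results concern weak decompositions. We do not settle whether the subgraphs *induced* by the clusters can also have gap of order $\varepsilon^2/\log n$.

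## 2 Intuition Behind the Objective

We first fix notation, and then explain where recursive cutting is wasteful. Let $P$ be a Markov kernel on a set $V$ of $n\ge2$ states, reversible with respect to $\pi$, and let $\{X_t\}$ be the stationary chain. Write
$$Q(x,y)=\pi(x)P(x,y),\qquad \mathcal E(f)=\frac12\sum_{x,y}Q(x,y)\,(f(x)-f(y))^2 .$$
For a partition $\mathcal P$ of $V$, let $\mathcal P(x)$ be the part containing $x$, and define
$$\mathrm{cut}(\mathcal P)=\mathbb P[\mathcal P(X_0)\ne\mathcal P(X_1)],\qquad \mathrm{Var}_{\mathcal P}(f)=\mathbb E\,\mathrm{Var}\big(f(X_0)\mid\mathcal P(X_0)\big).$$
For the lazy walk on a weighted graph, $\mathrm{cut}(\mathcal P)$ is half the fraction of edge weight that joins different parts. The *weak spectral gap* $\gamma(\mathcal P)$ is the supremum of those $\gamma$ for which
$$\gamma\,\mathrm{Var}_{\mathcal P}(f)\le\mathcal E(f)\qquad\text{for all } f:V\to\mathbb R. \tag{1}$$
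Equivalently, the Laplacian dominates $\gamma$ times the sum of the Laplacians of the $\pi$-weighted complete graphs on the parts. In the multigrid literature, (1) is the approximation property of piecewise constant functions (see, e.g., Brannick, 2013). It holds whenever the chain restricted to each part has spectral gap at least $\gamma$.

Entropies and logarithms are natural. Put
$$H_t=H(X_t\mid X_0),\qquad h_t=H_{t+1}-H_t .$$
The sequence $h_t$ is nonincreasing (see Lemma A.1), and so
$$Th_T\le H_T\le\log n. \tag{2}$$

Suppose that we want a gap of $1/T$. A function violating (1) yields a cut of conductance about $T^{-1/2}$, which reveals about one bit of the state. Up to $\log n$ bits may be revealed in turn, at a total cost of $T^{-1/2}\log n$. The following example suggests that these costs should instead add in squares.

**Example 2.1 (Simultaneous Walks on Cycles).** Let $P$ move $d$ independent lazy walks on long cycles at once. A gap of $1/T$ requires each coordinate to be localized to scale $\sqrt T$. Cutting one coordinate at a time produces boxes, and cuts a fraction of order $d/\sqrt T$ when this is small. Rounder cells, obtained by correlated sampling, reduce the cost to order $\sqrt{d/T}$ (Raz, 2008; Kindler et al., 2008; Alon and Klartag, 2009). Here $h_T$ is of order $d/T$, so the improved cost is of order $\sqrt{h_T}$.

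A general chain has no coordinates, and the functions that violate (1) depend on the partition. We therefore look for an objective that detects such functions and is almost unchanged when all boundaries are redrawn. Define
$$\Phi(\mathcal P)=\tfrac12H(\mathcal P(X_0))-H(\mathcal P(X_0)\mid X_T),\qquad \Psi(\mathcal P)=\Phi(\mathcal P)-\sqrt T\,\mathrm{cut}(\mathcal P), \tag{3}$$
and set
$$D=1+Th_T .$$
Since $\Phi(\mathcal P)=I(\mathcal P(X_0);X_T)-\frac12H(\mathcal P(X_0))$, this is the objective of Strouse and Schwab (2016) applied to the pair $(X_0,X_T)$ studied by Tishby and Slonim (2000).

We show that $\Psi$ has two properties. First, if $\gamma(\mathcal P)$ is much smaller than $1/T$, then splitting a part increases $\Psi$. Second, *any* partition can be redrawn so that its cut is $O(\sqrt{D/T})$ while $\Phi$ falls by only $O(1+\log D)$, both in expectation. A maximizer of $\Psi$ must then have both a large gap and a small cut.

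## 3 Methods

Our method, given as Algorithm 1, is a local search for $\Psi$ with three steps: splitting, diffusing and rounding. It takes as input the kernel $P$ and an integer $T\ge1$. Throughout, $C_0=33000$; we have not tried to optimize constants.

> **Algorithm 1: Decompose**
>
> **input:** $P$, $T$  **output:** a partition $\mathcal P$
>
> Set $\mathcal P\leftarrow\{V\}$ and repeat:
> 1. If some $f$ has $\mathrm{Var}_{\mathcal P}(f)>C_0T\,\mathcal E(f)$, split a part as in Section 3.1.
> 2. Otherwise, if $\mathrm{cut}(\mathcal P)>6\sqrt{D/T}$, diffuse the labels as in Section 3.2. Draw independent roundings $\mathcal P'$ as in Section 3.3 until $\Psi(\mathcal P')\ge\Psi(\mathcal P)+0.3$, and set $\mathcal P\leftarrow\mathcal P'$.
> 3. Otherwise, return $\mathcal P$.

### 3.1 Split a Part

The test in the first step asks whether a quadratic form is positive semidefinite. Symmetric Gaussian elimination decides this and produces $f$ when it is not. We then try each way of splitting one part $S$ into $\{x\in S:f(x)>t\}$ and its complement in $S$, and keep a split that increases $\Psi$.

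### 3.2 Diffuse Labels

A *channel* is a stochastic matrix $K$ from $V$ to a finite set of labels. Its *label* is a random variable $W$ whose conditional law, given the whole chain, is $K(X_0,\cdot)$. Write $a(K)=I(W;X_0)$.

In this step we take $K$ to be the deterministic channel $x\mapsto\mathcal P(x)$. We choose an integer $k\ge0$ minimizing
$$a(P^kK)+\frac{2kD}{T}, \tag{4}$$
and return $L=P^kK$. Comparison with $k=0$ shows that only $k\le T\log n$ need be examined.

### 3.3 Round Labels

Draw independent standard exponential variables $\xi_w$, one for each label, and put
$$g(x)=\operatorname*{argmin}_{w\,:\,L(x,w)>0}\ \frac{\xi_w}{L(x,w)}. \tag{5}$$
The partition $\mathcal P'$ consists of the nonempty fibres of $g$. This is a form of the correlated sampling of Kleinberg and Tardos (2002). Li and El Gamal (2018) showed that it costs only a logarithmic amount of extra entropy, which is the feature we rely on.

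## 4 Applications

In this section, $\mathcal P$ is the output of Algorithm 1, whose guarantees are stated in Theorem 5.2.

### 4.1 Example 1: Stratified Markov Chain Monte Carlo

Suppose that $P$ is irreducible and that the weights $\pi(S)$ are known. To estimate $\pi(f)$, average $f$ over the visits of one run to each part, and combine the averages with these weights. Put $\bar f=f-\mathbb E[f\mid\mathcal P]$. By the Markov chain central limit theorem and Slutsky's lemma, the asymptotic variance is $2\langle\bar f,u\rangle_\pi-\|\bar f\|_\pi^2$, where $(I-P)u=\bar f$. Since $\bar f$ has mean zero on every part, (1) gives
$$\mathcal E(u)=\langle\bar f,u\rangle_\pi\le\|\bar f\|_\pi\sqrt{\mathrm{Var}_{\mathcal P}(u)}\le\|\bar f\|_\pi\sqrt{C_0T\,\mathcal E(u)} .$$
The asymptotic variance is therefore at most $2C_0T\,\mathrm{Var}_{\mathcal P}(f)$ for every $f$, however slowly the chain mixes.

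### 4.2 Example 2: Why Entropy Increments?

Consider a graph with arbitrary edge weights in which every ball of radius $r$ has at most $(2r+1)^d$ vertices, where $d\ge1$. Then $H_T\le d\log(2T+1)$. By (2), a weak gap of order $1/T$ costs a cut of order $\sqrt{d\log(2T+1)/T}$, whatever the size of the graph.

At many scales the logarithm disappears. For every $J\ge1$, monotonicity of $h_t$ gives
$$\sum_{j=1}^J2^jh_{2^j}\le2H_{2^J}\le 2d(J+2)\log2\le 4.5\,dJ .$$
Hence at least half of the times $T\in\{2,4,\dots,2^J\}$ satisfy $Th_T\le9d$, and at these times $\mathrm{cut}(\mathcal P)\le6\sqrt{10d/T}$. The rate in Example 2.1 thus holds with no product structure or symmetry.

## 5 Convergence and Optimality

The proofs are collected in the Supplementary Material.

### 5.1 Convergence

**Assumptions 5.1.** The kernel $P$ is reversible with respect to a strictly positive distribution $\pi$ on $n\ge2$ states, and $P(x,x)\ge\frac12$ for all $x$.

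Laziness is only a normalization, since replacing $P$ by $(I+P)/2$ halves both $\mathrm{cut}$ and $\mathcal E$.

**Theorem 5.2 (Entropy Bound).** *Under Assumptions 5.1, for every integer $T\ge1$ there is a partition $\mathcal P$ with*
$$\mathrm{cut}(\mathcal P)\le6\sqrt{h_T+\frac1T},\qquad \gamma(\mathcal P)\ge\frac1{C_0T},\qquad H(\mathcal P(X_0))\le2I(X_0;X_T).$$
*Every maximizer of $\Psi$ has these properties. Algorithm 1 terminates almost surely and returns such a partition. Its expected running time is polynomial in $n$ and $T$, counting real arithmetic, comparisons, logarithms, square roots and exponential random variables at unit cost.*

### 5.2 Optimality

Let $\gamma^*(n,\varepsilon)$ be the infimum, over chains on at most $n$ states that satisfy Assumptions 5.1, of the largest $\gamma(\mathcal P)$ among partitions with $\mathrm{cut}(\mathcal P)\le\varepsilon$.

**Theorem 5.3 (Optimal Trade-off).** *There are absolute constants $c,C>0$ such that, for all $n\ge2$ and $0<\varepsilon\le1$,*
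$$\gamma^*(n,\varepsilon)\ge\frac{c\,\varepsilon^2}{\log n},$$
*and, for all sufficiently large $n$ and $n^{-1/2}\le\varepsilon\le1/24$,*
$$\gamma^*(n,\varepsilon)\le\frac{C\,\varepsilon^2}{\log n}.$$
*The second bound is witnessed by lazy walks on connected unweighted graphs.*

Refining a partition cannot decrease $\gamma(\mathcal P)$. One may therefore run a classical decomposition inside each part, and obtain its guarantee on induced conductance together with the optimal weak spectral gap.

---

# Supplementary Material

Assumptions 5.1 are in force throughout. We write $K_x=K(x,\cdot)$, and $d_{\mathrm{TV}}$ denotes total variation distance.

## A Diffusing

Let $W$ be the label of a channel $K$. By reversibility, the law of $X_0$ given $X_t=y$ is $P^t(y,\cdot)$, so
$$I(W;X_t)=a(P^tK).$$
We extend $\Phi$ to channels by
$$\Phi(K)=a(P^TK)-\tfrac12a(K)=\tfrac12I(W;X_0)-I(W;X_0\mid X_T). \tag{6}$$
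For a deterministic channel this agrees with (3).

The monotonicity in the next lemma is classical (Kaimanovich and Vershik, 1983).

**Lemma A.1.** *For every channel $K$ and all integers $t\ge s\ge0$,*
$$a(P^tK)-a(P^{t+1}K)\le h_s .$$
*In particular, $h_t$ is nonincreasing.*

*Proof.* Replacing $K$ by $P^{t-s}K$, we may assume $t=s$. By the Markov property and conditional data processing,
$$I(W;X_s)-I(W;X_{s+1})=I(W;X_s\mid X_{s+1})\le I(X_0;X_s\mid X_{s+1}).$$
The right side equals $I(X_0;X_s)-I(X_0;X_{s+1})=h_s$. Taking $K$ to be the identity in the statement gives $h_t\le h_s$. ∎

**Lemma A.2.** *Let $K$ be a channel, let $k$ minimize (4), and put $L=P^kK$. Then*
$$\Phi(L)\ge\Phi(K),\qquad a(L)-a(PL)\le\frac{2D}T,\qquad a(L)-a(P^TL)\le2D .$$

*Proof.* Write $a_t=a(P^tK)$. Comparing $k$ with $k+1$ and with $k+T$ in (4) gives the last two claims. Comparing $k$ with $0$ gives $a_k\le a_0-2kD/T$. By Lemma A.1, $a_{T+k}\ge a_T-kh_T\ge a_T-kD/T$. Therefore
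$$\Phi(L)=a_{T+k}-\tfrac12a_k\ge a_T-\tfrac12a_0=\Phi(K).\qquad∎$$

Bounds of the following type, which control total variation by an entropy increment, appear in Erschler and Karlsson (2010) and Benjamini et al. (2015).

**Lemma A.3.** *For every channel $L$,*
$$\mathbb E\,d_{\mathrm{TV}}(L_{X_0},L_{X_1})\le\sqrt{\tfrac12\big(a(L)-a(PL)\big)} .$$

*Proof.* Laziness gives $\sum_{x\ne y}Q(x,y)\le Q(y,y)$ for each $y$. Hence
$$\mathbb E\,d_{\mathrm{TV}}(L_{X_0},L_{X_1})\le\sum_y\sum_{x\ne y}Q(x,y)\Big[d_{\mathrm{TV}}\big(L_x,(PL)_y\big)+d_{\mathrm{TV}}\big(L_y,(PL)_y\big)\Big]\le\mathbb E\,d_{\mathrm{TV}}\big(L_{X_0},(PL)_{X_1}\big).$$
If $W$ is the label of $L$, then
$$a(L)-a(PL)=I(W;X_0\mid X_1)=\mathbb E\,\mathrm{KL}\big(L_{X_0}\,\|\,(PL)_{X_1}\big).$$
Pinsker's and Jensen's inequalities finish the proof. ∎

## B Rounding

Parts (a) and (b) below are standard. Part (c) is the discrete case of the strong functional representation lemma of Li and El Gamal (2018), with different constants. We include proofs for completeness.

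**Lemma B.1.** *Let $L$ be a channel and let $g$ be given by (5).*

*(a) For each $x$, the label $g(x)$ has law $L_x$.*

*(b) For all $x,y$, we have $\mathbb P[g(x)\ne g(y)]\le2\,d_{\mathrm{TV}}(L_x,L_y)$.*

*(c) Let $X$ have any law $\mu$ on $V$, and let $\kappa$ be the mutual information between $X$ and a label drawn from $L_X$. Let $H_\mu(g)$ be the entropy of $g(X)$ for fixed $\xi$. Then*
$$\mathbb E_\xi H_\mu(g)\le\kappa+2+\log(\kappa+2).$$

*Proof.* (a) The variables $\xi_w/L(x,w)$ are independent exponentials whose rates sum to one. This proves (a), and also shows that their minimum is a standard exponential.

(b) Put $\delta=d_{\mathrm{TV}}(L_x,L_y)$. If $L(x,w)L(y,w)>0$, then conditioning on $\xi_w$ gives
$$\mathbb P[g(x)=g(y)=w]=\left(\sum_v\max\Big\{\frac{L(x,v)}{L(x,w)},\frac{L(y,v)}{L(y,w)}\Big\}\right)^{-1}\ge\frac{\min\{L(x,w),L(y,w)\}}{1+\delta}.$$
Summing over $w$ gives $\mathbb P[g(x)=g(y)]\ge(1-\delta)/(1+\delta)\ge1-2\delta$.

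(c) Let $\nu=\mu L$, and define
$$r_w=\frac{\nu(w)}{\xi_w},\qquad s=1+\frac1{\kappa+1},\qquad Z=\sum_wr_w^s .$$
Entropy is at most cross-entropy with respect to the distribution $r_w^s/Z$, so
$$H_\mu(g)\le s\,\mathbb E_X\log\frac{\xi_{g(X)}}{\nu(g(X))}+\log Z .$$
For each $x$, the variable $\xi_{g(x)}/L(x,g(x))$ has mean one, so its logarithm has nonpositive mean. Together with (a), this gives
$$\mathbb E_{\xi,X}\log\frac{\xi_{g(X)}}{\nu(g(X))}\le\mathbb E_{\xi,X}\log\frac{L(X,g(X))}{\nu(g(X))}=\kappa .$$

It remains to bound $\mathbb E\log Z$. With $R=\max\{1,\max_wr_w\}$, we have $Z\le R^s\sum_w\min\{r_w,1\}^s$. Since $\mathbb P[r_w>u]\le\nu(w)/u$,
$$\mathbb E\log R\le\int_0^\infty e^{-t}\,dt=1,\qquad \mathbb E\sum_w\min\{r_w,1\}^s\le\int_0^1su^{s-2}\,du=\kappa+2 .$$
By Jensen's inequality, $\mathbb E\log Z\le s+\log(\kappa+2)$. The claim follows because $s(\kappa+1)=\kappa+2$. ∎

We apply part (c) conditionally on $X_T$. This is what removes all dependence on $n$.

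**Lemma B.2.** *Let $\mathcal P$ be any partition, and obtain $\mathcal P'$ from it by diffusing and rounding. Then*
$$\mathbb E\,\Psi(\mathcal P')\ge\Psi(\mathcal P)+\sqrt T\,\mathrm{cut}(\mathcal P)-5.4\sqrt D .$$

*Proof.* Let $L$ be the diffused channel. By Lemmas B.1(b), A.3 and A.2,
$$\mathbb E\,\mathrm{cut}(\mathcal P')\le2\sqrt{D/T}. \tag{7}$$

Take $\xi$ independent of the chain and put $W=g(X_0)$. By Lemma B.1(a), $W$ is a label for $L$. Since $W$ is a function of $(X_0,\xi)$,
$$\mathbb E_\xi H(\mathcal P'(X_0))=I(W;X_0\mid\xi)=I(W,\xi;X_0)\ge I(W;X_0). \tag{8}$$

Put $\kappa=I(W;X_0\mid X_T)=a(L)-a(P^TL)$, which is at most $2D$ by Lemma A.2. Apply Lemma B.1(c) to the law of $X_0$ given $X_T=y$, and average over $y$ using concavity of the logarithm. This gives
$$\mathbb E_\xi H(\mathcal P'(X_0)\mid X_T)\le\kappa+2+\log(2D+2). \tag{9}$$

By (6), (8), (9) and Lemma A.2,
$$\mathbb E\,\Phi(\mathcal P')\ge\Phi(L)-2-\log(2D+2)\ge\Phi(\mathcal P)-2-\log(2D+2).$$
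Since $D\ge1$, we have $2+\log(2D+2)\le2+\log4+2(\sqrt D-1)\le3.4\sqrt D$. Combining this with (7) gives $\mathbb E\,\Psi(\mathcal P')\ge\Phi(\mathcal P)-5.4\sqrt D$, which is the claim. ∎

## C Splitting

**Lemma C.1.** *Let $\mathcal P$ be a partition and let $f:V\to\mathbb R$. Suppose that no split of a single part along a level set of $f$ increases $\Psi$. Then $\mathrm{Var}_{\mathcal P}(f)\le C_0T\,\mathcal E(f)$.*

*Proof.* **Step 1: a resampling chain on each part.** Fix $S\in\mathcal P$. For $y$ with $p_S(y):=\mathbb P[X_0\in S,\,X_T=y]>0$, let $\mu_{S,y}$ be the law of $X_0$ given this event. For $x,x'\in S$, define
$$M_S(x,x')=\sum_yp_S(y)\,\mu_{S,y}(x)\,\mu_{S,y}(x').$$
This matrix is symmetric, with row sums $\pi(x)$. Let $Q_S$ be the restriction of $Q$ to $S\times S$, whose row sums are at most $\pi(x)$. For a symmetric matrix $N$ on $S$, write
$$\mathcal E_N(f)=\tfrac12\sum_{x,x'\in S}N(x,x')(f(x)-f(x'))^2 .$$
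Clearly $\sum_S\mathcal E_{Q_S}(f)\le\mathcal E(f)$. Moreover,
$$\begin{aligned}\sum_S\mathcal E_{M_S}(f)&=\mathbb E\,\mathrm{Var}\big(f(X_0)\mid X_T,\mathcal P(X_0)\big)\le\mathbb E\,\mathrm{Var}\big(f(X_0)\mid X_T\big)\\&=\langle f,(I-P^{2T})f\rangle_\pi\le2T\,\mathcal E(f),\end{aligned} \tag{10}$$
because $1-\lambda^{2T}\le2T(1-\lambda)$ for each eigenvalue $\lambda\in[0,1]$ of $P$.

**Step 2: an isoperimetric inequality.** Let $A\subset S$, let $q=\pi(A)/\pi(S)\in(0,\frac12]$, and suppose that splitting $S$ into $A$ and $S\setminus A$ does not increase $\Psi$. We claim that
$$\pi(A)\le6\sqrt T\,Q_S(A,S\setminus A)+64\,M_S(A,S\setminus A). \tag{11}$$

Let $\eta$ be the binary entropy function, let $\mathbb E_S$ denote expectation given $X_0\in S$, and put $U=\mu_{S,X_T}(A)$. The split raises $H(\mathcal P(X_0))$ by $\pi(S)\eta(q)$, raises $H(\mathcal P(X_0)\mid X_T)$ by $\pi(S)\mathbb E_S\eta(U)$, and raises the cut by $2Q_S(A,S\setminus A)$. Our assumption therefore says
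$$\pi(S)\Big(\tfrac12\eta(q)-\mathbb E_S\eta(U)\Big)\le2\sqrt T\,Q_S(A,S\setminus A).$$

Suppose first that $\mathbb E_S\eta(U)\le\eta(q)/4$. Since $\eta(q)\ge2q\log2$, we get
$$\sqrt T\,Q_S(A,S\setminus A)\ge\frac{\log2}{4}\,\pi(A)\ge\frac{\pi(A)}6,$$
and (11) holds.

Otherwise, put $m=\mathbb E_S\min\{U,1-U\}$. By concavity, $\eta(m)\ge\mathbb E_S\eta(U)>\eta(q)/4$. On the other hand, the bounds $\eta(z)\le z(1+\log(1/z))$ and $\log(1/q)\ge\log2$ give
$$\eta\Big(\frac q{32}\Big)\le\frac q{32}\Big(6+\frac1{\log2}\Big)\log\frac1q\le\frac q4\log\frac1q\le\frac{\eta(q)}4 .$$
As $\eta$ is increasing on $[0,\frac12]$, it follows that $m>q/32$. Hence
$$M_S(A,S\setminus A)=\pi(S)\,\mathbb E_S[U(1-U)]\ge\tfrac12\pi(S)\,m\ge\frac{\pi(A)}{64},$$
and (11) holds in this case too.

**Step 3: Cheeger's argument for two chains at once.** We follow the usual proof of Cheeger's inequality (see Lawler and Sokal, 1988). Let $v$ be $f|_S$ minus a $\pi$-median of $f$ on $S$. Put $F=v|v|$ and $\|v\|^2=\sum_{x\in S}\pi(x)v(x)^2$.

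For $t>0$, the sets $\{F>t\}$ and $\{F<-t\}$ have measure at most $\pi(S)/2$. Each is empty or is one side of a split along a level set of $f$. Integrating (11) over these sets gives
$$\|v\|^2\le\sum_{\{x,x'\}\subset S}\Big(6\sqrt T\,Q_S(x,x')+64\,M_S(x,x')\Big)\,|F(x)-F(x')| .$$
We have $|F(x)-F(x')|\le|v(x)-v(x')|\,(|v(x)|+|v(x')|)$. For $N\in\{Q_S,M_S\}$, the Cauchy–Schwarz inequality and the bound on row sums then give
$$\sum_{\{x,x'\}\subset S}N(x,x')\,|F(x)-F(x')|\le\sqrt{2\,\mathcal E_N(f)}\;\|v\| .$$
Therefore
$$\|v\|^2\le4\big(36\,T\,\mathcal E_{Q_S}(f)+4096\,\mathcal E_{M_S}(f)\big).$$
The contribution of $S$ to $\mathrm{Var}_{\mathcal P}(f)$ is at most $\|v\|^2$. Summing over $S$ and using (10), we obtain
$$\mathrm{Var}_{\mathcal P}(f)\le4(36+8192)\,T\,\mathcal E(f)\le C_0T\,\mathcal E(f).\qquad∎$$

## D Proof of Theorem 5.2

Let $\mathcal P$ maximize $\Psi$ over the finitely many partitions of $V$. Lemma C.1 gives $\gamma(\mathcal P)\ge1/(C_0T)$. Lemma B.2 gives $\mathrm{cut}(\mathcal P)\le5.4\sqrt{D/T}$, and $D/T=h_T+1/T$.

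Since $\Psi(\{V\})=0$, we have $\Psi(\mathcal P)\ge0$. Any partition with $\Psi\ge0$ has $\Phi\ge0$, and so satisfies
$$H(\mathcal P(X_0))\le2I(\mathcal P(X_0);X_T)\le2I(X_0;X_T).$$
This proves the claims about maximizers.

Now consider Algorithm 1. By Lemma C.1, the first step always finds a split that increases $\Psi$. Thus $\Psi$ never decreases, and the current partition always has $\Psi\ge0$. Also, $\Psi\le\frac12\log n$ for every partition.

In the second step, Lemma B.2 shows that the gain $\Psi(\mathcal P')-\Psi(\mathcal P)$ has mean at least $0.6\sqrt D\ge0.6$. The gain never exceeds $\frac12\log n$, so it is at least $0.3$ with probability at least $0.6/\log n$. Each execution of this step therefore needs $O(\log n)$ draws in expectation, and the step is executed at most $2\log n$ times.

There are at most $n-1$ consecutive splits, since each adds a part. Every channel that arises has at most $n$ labels, so each split, diffusion and draw takes time polynomial in $n$ and $T$. At termination, the first two inequalities of the theorem hold by the stopping rule, and the third holds because $\Psi\ge0$. ∎

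## E Proof of Theorem 5.3

**Lower bound.** Apply Theorem 5.2 with $T=\lceil36(1+\log n)/\varepsilon^2\rceil$. By (2), the partition has $\mathrm{cut}(\mathcal P)\le\varepsilon$, and
$$\gamma(\mathcal P)\ge\frac{\varepsilon^2}{37\,C_0\,(1+\log n)} .$$

**Upper bound.** Let $n\ge2^{72}$, and put
$$d=\Big\lfloor\tfrac13\log_2n\Big\rfloor\ge24,\qquad k=\Big\lfloor\frac1{24\varepsilon}\Big\rfloor\ge\frac1{48\varepsilon}.$$
Replace each edge of the hypercube $\{0,1\}^d$ by a path of $k$ edges. The resulting graph has at most $d2^dk\le dn^{5/6}/24\le n$ vertices. Let $P$ be its lazy simple random walk.

Let $F=(f_1,\dots,f_d):V\to[0,1]^d$ be the identity on the corners, extended linearly along each path. Across each edge, exactly one coordinate changes, and it changes by $1/k$. Hence
$$\sum_{i=1}^d\mathcal E(f_i)=\frac1{4k^2}. \tag{12}$$

Suppose that $\mathrm{cut}(\mathcal P)\le\varepsilon$, so that at most a $2\varepsilon$ fraction of the edges are cut. Call a path *broken* if it contains a cut edge. The fraction $\delta$ of broken paths is at most $2\varepsilon k\le1/12$.

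Choose a uniform edge. Let $X$ be a uniform endpoint of this edge, and let $Y$ be a uniform end of the path containing it. Then $X\sim\pi$ and $Y$ is uniform on $\{0,1\}^d$. Write $Y_{-i}$ for the coordinates of $Y$ other than the $i$th. If the path through $Y$ in direction $i$ is unbroken, then $Y_i$ is a fair bit given $Y_{-i}$ and $\mathcal P(Y)$. Therefore
$$\sum_i\mathbb E\,\mathrm{Var}\big(Y_i\mid\mathcal P(Y)\big)\ge\sum_i\mathbb E\,\mathrm{Var}\big(Y_i\mid Y_{-i},\mathcal P(Y)\big)\ge\frac{(1-\delta)d}4 .$$

For $S\in\mathcal P$, put $b(S)=\mathbb E[F(X)\mid X\in S]\in[0,1]^d$. If the chosen path is unbroken, then $\mathcal P(Y)=\mathcal P(X)$ and $\|Y-F(X)\|_2\le1$. In all cases $\|Y-b(\mathcal P(Y))\|_2^2\le d$. It follows that
$$\frac{(1-\delta)d}4\le\mathbb E\,\|Y-b(\mathcal P(Y))\|_2^2\le\delta d+2+2\sum_i\mathrm{Var}_{\mathcal P}(f_i).$$
Since $\delta\le1/12$ and $d\ge24$, this gives $\sum_i\mathrm{Var}_{\mathcal P}(f_i)\ge d/32$. Summing (1) over $f_1,\dots,f_d$ and using (12), we conclude that
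$$\gamma(\mathcal P)\le\frac8{dk^2}\le\frac{8\cdot48^2\,\varepsilon^2}{d}\le\frac{C\varepsilon^2}{\log n}.\qquad∎$$
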